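\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[letterpaper,margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\msV}{\mathscr{V}}
\newcommand{\msM}{\mathscr{M}}
\newcommand{\msC}{\mathscr{C}}
\newcommand{\Slg}{S_{\textup{lg}}}
\newcommand{\Sel}{\textup{Sel}}
\newcommand{\cl}{\textup{cl}}
\newcommand{\loc}{\textup{loc}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[The period of $\sqrt d$ modulo $4$]{The distribution of the period of $\sqrt{d}$ modulo $4$}
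\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the distribution modulo $4$ of the period length of the continued fraction of $\sqrt d$. The period is divisible by $4$ for half of all squarefree $d$, and for an explicit proportion, about $55\%$, of all positive integers $d$. We also prove an arcsine law for the central partial quotient. As a consequence, for any $t>0$, classical universal quadratic forms over $\QQ(\sqrt d)$ need at least $d^{1/2-t}$ variables for a positive proportion of squarefree $d$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given a positive nonsquare integer $d$, write
\[\sqrt d=[a_0;\overline{a_1,\dots,a_{\ell}}],\]
with the period $\ell=\ell(d)$ taken as small as possible. The period is odd exactly when $x^2-dy^2=-1$ is soluble, which happens for a set of $d$ of density zero. Its parity has been studied closely. Fouvry and Kl\"uners \cite{FK10} bounded the proportion of odd periods among the squarefree $d$ with no prime factor equal to $3$ mod $4$, and Koymans and Pagano \cite{KP22} showed that this proportion is the one conjectured by Stevenhagen.

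The goal of this paper is to find the distribution of $\ell(d)$ modulo $4$. Explicit criteria for this residue are available when $d$ has few prime factors.

\begin{ex}
\label{ex:pq}
If $p\equiv 3 \bmod 4$ is prime, then $4$ divides $\ell(p)$ if and only if $p\equiv 7\bmod 8$; see \cite[Section 2]{KM}. If $p<q$ are primes equal to $3$ mod $4$, then $4$ divides $\ell(pq)$ if and only if $p$ is a square mod $q$ \cite{Fri, DCS}.
\end{ex}

The second criterion is reversed if $p>q$. So the residue of $\ell(d)$ depends on the sizes of the prime factors of $d$ as well as on their Legendre symbols. For general $d$, these two kinds of information do not suffice, since the answer also involves the $2$-primary part of a class group to an unbounded depth. As far as we know, neither even residue class had been shown to occur with positive lower density.

\begin{thm}
\label{thm:period}
For an odd prime $p$, take $2^{e_p}$ to be the exact power of $2$ dividing $p^2-1$, and take
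\[\delta=\frac{211}{448}\prod_{p>2}\left(1-\frac{1-2^{2-e_p}}{2p(p+1)}\right)\approx 0.450.\]
Then the set of $d$ with $\ell(d)\equiv 2\bmod 4$ has natural density $\delta$, and the set of $d$ with $\ell(d)\equiv 0\bmod 4$ has natural density $1-\delta$. Among squarefree $d$, each of these sets has relative density $1/2$.
\end{thm}

The proof rests on a factorization that goes back to Legendre and Dirichlet. Given squarefree $d>1$, take $\ve_d>1$ to be the generator of the totally positive units of $\QQ(\sqrt d)$, and write
\[\Tr\ve_d+2=A(d)\,x^2,\qquad \Tr\ve_d-2=B(d)\,y^2\]
with $A(d)$ and $B(d)$ squarefree. The product $A(d)B(d)$ is $d$ or $4d$. The frequency of certain fixed factors is studied in \cite{KP22, KP20}. We instead need the size of the factors for a typical $d$, and we find that $A(d)$ has the size of a random divisor of $d$.

\begin{thm}
\label{thm:arcsine}
For $0\le t\le 1$, the squarefree $d$ with $A(d)\le d^t$ have relative density $\frac2\pi\arcsin\sqrt t$. For $0\le t\le 1/2$, the squarefree $d$ with even period and with $a_{\ell/2}\le d^t$ have relative density $\frac2\pi\arcsin 2t$.
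\end{thm}

This has an application to quadratic forms. Take $R(d)$ to be the least rank of a totally positive lattice over the integers of $\QQ(\sqrt d)$ that is classical, meaning that its bilinear form is integral, and that represents every totally positive integer. Blomer and Kala \cite{BK} proved $R(d)\ll \sqrt d\,(\log d)^2$. Kala, Yatsyna, and \.Zmija \cite{KYZ} proved $R(d)\ge d^{1/12-\epsilon}$ for almost all squarefree $d$. We show that the exponent $1/2$ cannot be lowered even after removing a set of density zero.

\begin{cor}
\label{cor:universal}
For $0<t<1/2$, the squarefree $d$ with $R(d)\ge d^{1/2-t}$ have lower relative density at least $\frac2\pi\arcsin\sqrt t$.
\end{cor}

All of these results are unconditional.

\subsection{Our method}
We work in the grids of Smith \cite{Smi1, Smi2}, where each prime factor of $d$ varies independently in a short interval. The $2$-power roots of $\ve_d$ define a $2$-adic cocycle. Its values on generators of inertia satisfy a system of linear equations over $\Z_2$ with one more unknown than equation, and these values mod $2$ list the prime factors of $A(d)$. We show that the solution of this system is distributed like the solution of a random system.

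Modulo $2$, the system is given by a R\'edei matrix, and its kernel is a fixed point Selmer group in the language of \cite{Smi2}. We study it in a random matrix model of the kind used by Gerth \cite{Ger}. As in \cite{HB} and \cite[Section 10]{Smi2}, we pass from moments to a distribution using an entire function.

The higher digits of the system are sums of Magnus coefficients of Frobenius elements. These are the Milnor invariants of primes studied by Morishita \cite{Mor}. We use the observation of \cite{Smi1} that an alternating sum over a cube of twists leaves only a term that can be controlled analytically. Our implementation of it is self-contained. We lift Frobenius elements at random to a free pro-$2$ group, so that the Magnus coefficients are defined on the whole grid. The Cauchy--Schwarz inequality and the Chebotarev density theorem then give the cancellation we need.

\subsection{An overview of this paper}
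Section \ref{sec:results} states Theorem \ref{thm:main}, which gives the joint distribution of the size of $A(d)$ and the local behavior of $\ve_d$. Section \ref{sec:applications} derives the results above from it.

Section \ref{sec:local} attaches a $2$-adic matrix to each point of a grid. Section \ref{sec:redei} studies its reduction mod $2$ in a random model, and Section \ref{sec:ignorable} bounds character sums in its higher digits. Section \ref{sec:gridding} divides the integers into grids and justifies the random model. We prove Theorem \ref{thm:main} in Section \ref{sec:distribution}.

\section{Main results}
\label{sec:results}

\begin{notat}
\label{notat:AB}
Take $m>1$ squarefree. Given a totally positive unit $\eta\ne1$ of $\QQ(\sqrt m)$, take $A(\eta)$ and $B(\eta)$ to be the squarefree parts of $\Tr\eta+2$ and $\Tr\eta-2$. Their greatest common divisor divides $2$, and their product is $m$ times a square. So their product is $m$ or $4m$, and both divide $2m$.

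The number $\eta^{1/2}+\eta^{-1/2}$ is an integer multiple of $\sqrt{A(\eta)}$. It follows that $A(\eta^j)$ is $A(\eta)$ for odd $j$ and is $1$ for even $j>0$. If $A(\eta)=1$, then $\eta^{1/2}$ is a positive rational multiple of $1+\eta$, and hence is a totally positive unit. So $A(m)=A(\ve_m)$ is never $1$.
\end{notat}

\begin{notat}
\label{notat:family}
Fix a finite set of primes $\msV$ containing $2$. For $v\in\msV$, fix a class $\theta_v$ in $\QQ_v^\times/(\QQ_v^\times)^2$, which we assume is a unit class if $v$ is odd. Also fix a squarefree positive integer $g$ with no prime factor in $\msV$. Take $\msM$ to be the set of squarefree multiples $m>1$ of $g$ that lie in $\theta_v$ for every $v\in \msV$, and take $\msM(H)$ to be its set of elements up to $H$.

Take $U_v$ to be the group of elements of norm $1$ in the maximal order of the quadratic algebra $\QQ_v[\sqrt{\theta_v}]$. For $m \in \msM$, the unit $\ve_m$ gives an element of $U_v$ that is well defined up to inversion. Fix an open subgroup $U'_v$ of $U_v$ whose index is a power of $2$, and take
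\[\varrho=\prod_{v\in\msV}[U_v:U'_v]^{-1}.\]
Implicit constants may depend on all of these data.

Given a continuous function $\varphi:\mathbb{R}\to\mathbb{R}$ and an integer $n>1$, take $\overline\varphi(n)$ to be the mean of $\varphi(\log a/\log n)$ over the positive divisors $a$ of $n$.
\end{notat}

\begin{thm}
\label{thm:main}
With all notation as above, as $H$ tends to infinity we have
\[\sum_{\substack{m\in\msM(H)\\ \ve_m\in U'_v\text{ for all }v\in\msV}}\varphi\left(\frac{\log A(m)}{\log m}\right)\,=\,\varrho\sum_{m\in\msM(H)}\overline\varphi(m)\,+\,o(H).\]
\end{thm}

\begin{rmk}
Our method sees the $\Z_2$-span of $\ve_m$, so it cannot tell $\ve_m$ from $\ve_m^3$. This is why the local conditions are given by subgroups. We prove nothing about the distribution mod $4$ of the odd periods within their set of density zero.
\end{rmk}

\section{Continued fractions and universal forms}
\label{sec:applications}

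In this section, we assume Theorem \ref{thm:main} and prove the results of the introduction. We use the theorem of Deshouillers, Dress, and Tenenbaum \cite{DDT} that
\begin{equation}
\label{eq:DDT}
\lim_{H\to\infty}\frac1H\sum_{1<n\le H}\overline\varphi(n)=\frac1\pi\int_0^1\frac{\varphi(t)\,dt}{\sqrt{t(1-t)}}.
\end{equation}

\subsection{The middle of the period}
Write $d=f^2m$ with $m$ squarefree. After removing a set of $d$ of density zero, we may assume that $m$ has a prime factor equal to $3$ mod $4$. Then every unit has norm $1$, and $\ell(d)=2h$ is even. The fundamental unit of $\Z[\sqrt d]$ is $\eta=\ve_m^j$, where $j\ge 1$ is minimal with $\ve_m^j\in\Z[\sqrt d]$.

We recall some standard facts \cite[Chapter 3]{JW}. Take $Q$ to be the denominator of the $h$th complete quotient $(P+\sqrt d)/Q$, and take $\beta=p_{h-1}+q_{h-1}\sqrt d$, where $p_i/q_i$ are the convergents. Then
\begin{equation}
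\label{eq:middle}
Q\mid 2d,\qquad N\beta=(-1)^hQ,\qquad \eta=\beta^2/Q,\qquad a_h<2\sqrt d/Q<a_h+2.
\end{equation}
In particular, $0<Q<2\sqrt d$.

\begin{prop}
\label{prop:middle}
The squarefree part of $Q$ is $A(\eta)$ if $h$ is even, and is $B(\eta)$ if $h$ is odd. If $f$ and $\epsilon>0$ are fixed and $m$ is sufficiently large, we have the following:
\begin{itemize}
\item If $j$ is even, or if $j$ is odd and $A(m)<m^{1/2-\epsilon}$, then $\ell(d)\equiv0\bmod4$.
\item If $j$ is odd and $A(m)>m^{1/2+\epsilon}$, then $\ell(d)\equiv2\bmod4$.
\end{itemize}
\end{prop}
\begin{proof}
From \eqref{eq:middle}, we have $\Tr\eta+2(-1)^h=(\Tr\beta)^2/Q$, giving the first claim. So $h$ is even if $B(\eta)>2\sqrt d$, and is odd if $A(\eta)>2\sqrt d$. The pair $(A(\eta),B(\eta))$ is $(1,m)$ for even $j$ and is $(A(m),B(m))$ for odd $j$. The rest follows from $A(m)B(m)\ge m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arcsine}]
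For fixed $k$, the difference $\overline\varphi(k^2n)-\overline\varphi(n)$ tends to $0$, since random divisors of $k^2n$ and $n$ may be coupled to have bounded ratio. By M\"obius inversion, the mean of $\overline\varphi$ over squarefree integers is also given by \eqref{eq:DDT}. Apply Theorem \ref{thm:main} with $\msV=\{2\}$, $g=1$, and $U_2'=U_2$, and sum over $\theta_2$. This gives the first claim.

For squarefree $d$, the integer $Q$ is at most $4$ times its squarefree part. Proposition \ref{prop:middle} and the bound $Q<2\sqrt d$ then give $Q\asymp\min(A(d),B(d))$. By \eqref{eq:middle},
\[\frac{\log a_h}{\log d}=\left|\frac{\log A(d)}{\log d}-\frac12\right|+o(1),\]
and the second claim follows from the first.
\end{proof}

\subsection{The effect of square factors}
For any prime $p$, take $U_p$ to be the norm one group of the maximal order of $\QQ_p[\sqrt m]$. Take $U_p'$ to be the subgroup of elements with an odd power in $\Z_p[\sqrt d]$, and take $I_p(d)=[U_p:U'_p]$. Then $j$ is odd if and only if $\ve_m$ lies in $U'_p$ for all $p$.

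\begin{prop}
\label{prop:index}
For odd $p$, we have $I_p(d)=1$ unless $p\mid f$ and $p\nmid m$, and the mean of $I_p(d)^{-1}$ over $d$ is
\[1-\frac{1-2^{2-e_p}}{2p(p+1)}.\]
We have $I_2(d)=1$ if $f$ is odd, and the mean of $I_2(d)^{-1}$ is $211/224$.
\end{prop}
\begin{proof}
The integer $I_p(d)$ is the $2$-part of the index of $U_p\cap\Z_p[\sqrt d]$ in $U_p$. Suppose $p$ is odd. If $p\nmid f$ or $p\mid m$, this index is a power of $p$. Otherwise, $U_p$ is an extension of a cyclic group of order $p-(\frac mp)$ by a pro-$p$ group, and $U_p\cap\Z_p[\sqrt d]$ has image $\pm1$ in the cyclic group. So $I_p(d)$ is $1$ for one value of $(\frac mp)$ and is $2^{e_p-2}$ for the other. Each of these two cases has density $1/(2p(p+1))$.

For $p=2$, take $U^{(i)}=U_2\cap\Z_2[2^i\sqrt m]$. The index of $U^{(0)}$ in $U_2$ divides $3$. The index of $U^{(i+1)}$ in $U^{(i)}$ is $2$ if $x^2-my^2=1$ has a solution in $\Z_2$ where $y$ has valuation $i$, and is $1$ otherwise. Such a solution exists for $i=0$ exactly when $m\equiv3\bmod4$, for $i=1$ exactly when $m$ is even, and for every $i\ge2$.

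Now take $i$ to be the valuation of $f$. The values of $I_2(d)$ for $m\equiv1,2,3\bmod 4$ are
\[(1,1,1)\text{ if }i=0,\qquad(1,1,2)\text{ if }i=1,\qquad(2^{i-2},2^{i-1},2^{i-1})\text{ if }i\ge2.\]
Each case has density $4^{-i-1}$, so the mean of $I_2(d)^{-1}$ is $\frac34+\frac5{32}+\frac1{28}=\frac{211}{224}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:period}]
Fix $f$. We partition the squarefree $m$ into finitely many families $\msM$, taking $g$ to be the product of the odd primes dividing both $f$ and $m$ and taking $\msV$ to be the set of other primes dividing $2f$.

By symmetry, a random divisor of $m$ exceeds $\sqrt m$ with probability $1/2$. By \eqref{eq:DDT}, the probability that it lies between $m^{1/2-\epsilon}$ and $m^{1/2+\epsilon}$ has mean $O(\epsilon)+o(1)$ over $\msM(H)$. Apply Theorem \ref{thm:main} to continuous upper and lower approximations to the indicator of $(1/2,\infty)$. Proposition \ref{prop:middle} then gives
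\[\#\{d=f^2m\le H:\ \ell(d)\equiv2\bmod4\}=\frac12\sum_{d=f^2m\le H}\ \prod_pI_p(d)^{-1}+o(H).\]
The case $f=1$ is the claim for squarefree $d$.

Only $O(H/f_0)$ integers up to $H$ have $f>f_0$, so we may sum this estimate over $f$. The function $I_p$ is locally constant on $\Z_p\setminus\{0\}$ and is $1$ unless $p^2\mid d$. By the Chinese remainder theorem, the mean of $\prod_p I_p(d)^{-1}$ is the product of the means in Proposition \ref{prop:index}. This gives the density $\delta$. Since odd periods have density zero, the theorem follows.
\end{proof}

\subsection{Universal forms}
\begin{proof}[Proof of Corollary \ref{cor:universal}]
We use the trace argument of Kala and Tinkov\'a \cite{KT}. Take $\Delta$ to be the discriminant of $\QQ(\sqrt d)$, write $\Tr\ve_d-2=By^2$ with $B=B(d)$ and $y>0$, and take $\beta=(\ve_d-1)/y$. Then $\beta^2=B\ve_d$, so $\beta$ is a positive algebraic integer. It has norm $-B$.

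The ideal $(\beta)$ has a basis $B$, $(b+\sqrt\Delta)/2$. So it contains at least $\sqrt\Delta/B-1$ elements $\gamma=(b'+\sqrt\Delta)/2$ with $|b'|<\sqrt\Delta$. Each $\gamma/\beta$ is a totally positive integer. The element $\xi=\beta/\sqrt\Delta$ is totally positive, lies in the codifferent, and satisfies $\Tr(\xi\gamma/\beta)=1$.

If $q$ is a classical universal form of rank $R$, then $\Tr(\xi q)$ defines a positive definite integral $\Z$-lattice of rank $2R$. Such a lattice has at most $2R$ pairs of opposite vectors of norm $1$. So $2R\ge\sqrt\Delta/B-1$. By Theorem \ref{thm:arcsine}, $\log B(d)/\log d$ follows the arcsine law, and the corollary follows.
\end{proof}

\section{Local conditions for the fundamental unit in grids}
\label{sec:local}

For the rest of the paper, we fix the data of Notation \ref{notat:family}. We take $H$ to be large and write $N=\log\log H$. Legendre symbols $[a/p]$ and Hilbert symbols $(a,b)_p$ will be written additively, with values in $\FF_2$.

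\subsection{Grids and patterns}
By Page's theorem \cite[Chapter 14]{Dav}, there is an absolute $c>0$ so that, for $Q\ge3$, at most one real primitive character of conductor at most $Q$ has a real zero exceeding $1-c/\log Q$. If there is one, we call its conductor \emph{$Q$-exceptional}. This conductor tends to infinity with $Q$.

The following is a variant of the grids of \cite[Section 8]{Smi2}.

\begin{defn}
\label{defn:grid}
Call a prime \emph{small} if it is at most $\exp(N^3)$. Partition $(\exp(N^3),\infty)$ into consecutive intervals $(T,(1+N^{-2})T]$. A \emph{grid} is a product $X=\prod_{s\in S}X_s$ of disjoint sets, where each $X_s$ is either a single small prime outside $\msV$ or the set of all primes in one of these intervals. We require the prime factors of $g$ to be among the small primes used. Taking $\nu\in\{0,1\}$ to be the parity of the valuation of $\theta_2$, we attach to $x=(p_s)_s\in X$ the integer
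\[m(x)=2^\nu\prod_{s\in S}p_s.\]

Call $s$ \emph{large} if $X_s$ comes from an interval lying above $\exp(N^{10})$, and write $\Slg$ for the set of large indices. A large index is \emph{early} if its interval lies below $\exp(e^{N/4})$, and is \emph{late} if its interval lies above $\exp(e^{3N/4})$. The grid is \emph{good} if the following hold:
\begin{enumerate}
\item We have $\sqrt H\le m(x)\le H$ for all $x\in X$.
\item We have $|S|\le2N$ and $|S\setminus\Slg|\le(\log N)^2$, and there are at least $N/5$ early indices and at least $N/5$ late indices.
\item The $\exp(N^5)$-exceptional conductor, if it exists, does not divide $8$ times the product of the primes in $\msV$ and the small primes of the grid.
\end{enumerate}
\end{defn}

Until Section \ref{sec:gridding}, we fix a good grid and a large index $*$. All estimates will be uniform in these choices. If $X_s$ comes from an interval with left endpoint $T$, the prime number theorem gives
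\begin{equation}
\label{eq:Xs}
|X_s|\ge e^{-2N}T.
\end{equation}

\begin{defn}
Take
\[\msC=\QQ_2^\times/(\QQ_2^\times)^2\times\prod_{v\in\msV\setminus\{2\}}\Z_v^\times/(\Z_v^\times)^2,\]
and take $\msC_0$ to be its index two subgroup of unit classes. We write $\cl(a)$ for the class of $a$ in $\msC$, and we write $\theta=(\theta_v)_v$. The \emph{pattern} of $x\in X$ consists of the classes $\cl(p_s)$ and the symbols $[p_t/p_s]$ for distinct $s,t\in S$. It determines whether $\cl(m(x))=\theta$, which is the condition for $m(x)$ to lie in $\msM$.

Take $S_0=S\cup\{0\}$ and $p_0=2$. For $u\in\FF_2^{S_0}$, take $a_u=\prod_t p_t^{u_t}$. Writing $\alpha_s=[-1/p_s]$ and $\beta_s=[2/p_s]$, we define the R\'edei map $R:\FF_2^{S_0}\to\FF_2^S$ by
\begin{equation}
\label{eq:Redei}
(Ru)_s=(a_u,m(x))_{p_s}=\sum_{t\in S\setminus\{s\}}[p_t/p_s](u_s+u_t)+\alpha_su_s+\beta_s(u_0+\nu u_s).
\end{equation}
This map depends only on the pattern.
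\end{defn}

\subsection{The Kummer cocycle}
Fix embeddings of $\overline\QQ$ into $\mathbb{C}$ and into each $\overline{\QQ}_v$. Given squarefree $m>1$, take $\chi_m:G_\QQ\to\pm1$ to be the character of $\QQ(\sqrt m)$, and take $\rho_m:G_\QQ\to\Z_2^\times$ to be its product with the $2$-adic cyclotomic character. Choose compatible primitive roots of unity $\zeta_{2^i}$. Using the positive real roots of $\ve_m$, define $\kappa_m:G_\QQ\to\Z_2$ by
\[\sigma\big(\ve_m^{1/2^i}\big)^{\chi_m(\sigma)}=\zeta_{2^i}^{\kappa_m(\sigma)}\,\ve_m^{1/2^i}\quad\text{for all }i\ge1.\]
This is the Kummer cocycle of $\ve_m$ as a point on the norm one torus of $\QQ(\sqrt m)$. It satisfies
\[\kappa_m(\sigma\sigma')=\kappa_m(\sigma)+\rho_m(\sigma)\kappa_m(\sigma'),\]
and it vanishes on complex conjugation. The homomorphism $(\kappa_m,\rho_m)$ to $\Z_2\rtimes\Z_2^\times$ has pro-$2$ image and is unramified at the primes not dividing $2m$. Since $\sigma$ multiplies $\ve_m^{1/2}+\ve_m^{-1/2}$ by $(-1)^{\kappa_m(\sigma)}$, the reduction of $\kappa_m$ mod $2$ is the quadratic character of $\QQ(\sqrt{A(m)})$.

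Take $\Omega$ to consist of three elements of $G_{\QQ_2}$ dual to a basis of $\QQ_2^\times/(\QQ_2^\times)^2$, together with a Frobenius element at each odd $v\in\msV$. We write $\loc(\kappa_m)$ for $(\kappa_m(\sigma))_{\sigma\in\Omega}\in\Z_2^\Omega$. Evaluating quadratic characters on $\Omega$ identifies $\msC$ with $\FF_2^\Omega$.

\begin{prop}
\label{prop:local}
There is a direct summand $L$ of $\Z_2^\Omega$ of corank one, and a submodule $\Lambda\subseteq L$ of index $\varrho^{-1}$, so we have the following:
\begin{enumerate}
\item For $m\in\msM$, the vector $\loc(\kappa_m)$ lies in $L$. It lies in $\Lambda$ if and only if $\ve_m\in U'_v$ for all $v\in\msV$.
\item Every class $a$ in the image $\overline L$ of $L$ in $\msC$ satisfies $(a,\theta_2)_2=0$.
\end{enumerate}
\end{prop}
\begin{proof}
The restriction $\rho_v$ of $\rho_m$ to $G_{\QQ_v}$ depends only on $\theta_v$. Take $\mathbb{T}$ to be the norm one torus of $\QQ_v[\sqrt{\theta_v}]$. Since $H^1(\QQ_v,\mathbb{T})$ is finite, Kummer theory identifies $H^1(\QQ_v,\Z_2(\rho_v))$ with the pro-$2$ completion of $\mathbb{T}(\QQ_v)$. The group $\mathbb{T}(\QQ_v)$ is $U_v$ or $U_v\times\Z$. So the pro-$2$ completion $\widehat U_v$ of $U_v$ embeds in this cohomology group with torsion-free cokernel. Take $L_v$ to be the module of cocycles whose class lies in $\widehat U_v$.

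For odd $v$, the group $\widehat U_v$ consists of unramified classes. It has the same order as the group $\Z_2/(v-(\frac{\theta_v}v))$ of all unramified classes. So $L_v$ is the module of unramified cocycles, and evaluation at Frobenius identifies it with $\Z_2$.

For $v=2$, the three chosen elements generate the maximal pro-$2$ quotient of $G_{\QQ_2}$, so evaluation embeds $L_2$ in $\Z_2^3$. Both $\widehat U_2$ and the module of coboundaries have rank one, so $L_2$ has rank two. A cocycle in $L_2$ that is even on the generators is twice a cocycle, and this cocycle lies in $L_2$ because the cokernel above is torsion-free. So $L_2$ is a direct summand.

We take $L=\prod_vL_v$, and take $\Lambda$ to be the kernel of the surjection from $L$ to $\prod_vU_v/U'_v$. This gives (1). For (2), we may assume $\theta_2$ is nontrivial. By Hilbert's Theorem 90, any element of $U_2$ has the form $\gamma/\overline\gamma=\gamma^2/N\gamma$. Its Kummer class mod $2$ is the class of $N\gamma$, which is a norm from $\QQ_2(\sqrt{\theta_2})$.
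\end{proof}

\subsection{The main matrix}
Take $\Sigma=\bigcup_sX_s$, and take $\Gamma$ to be the Galois group of the maximal pro-$2$ extension of $\QQ$ unramified outside $\Sigma\cup\{2,\infty\}$. Take $\iota\in\Gamma$ to be complex conjugation. Choose $\tau\in\Gamma$ that negates $\sqrt2$ and fixes $\sqrt{-1}$ and all $\sqrt p$ with $p\in\Sigma$.

\begin{notat}
\label{notat:random}
For $p\in\Sigma$, choose a generator $\sigma_p$ of an inertia group at $p$, and a Frobenius element $\phi_p$ in the corresponding decomposition group that fixes $\sqrt p$. We have
\begin{equation}
\label{eq:tame}
\phi_p\sigma_p=\sigma_p^p\phi_p.
\end{equation}
Independently for each $p$, replace the pair $(\sigma_p,\phi_p)$ by its conjugate under a Haar random element of $\Gamma$.

The elements $\iota,\tau,(\sigma_p)_{p\in \Sigma}$ are dual to the basis $-1,2,(p)_{p\in\Sigma}$ of $H^1(\Gamma,\FF_2)$, so they generate $\Gamma$. Take $F$ to be the free pro-$2$ group on these generators. Choose lifts $\widetilde\phi_p\in F$ of the $\phi_p$, and lifts $\widetilde\sigma\in F$ of the $\sigma\in\Omega$, independently and Haar randomly in the fibers of $F\to\Gamma$.
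\end{notat}

These choices are made once for the whole grid. Given $x=(p_s)_s$, take $\rho_x$ to be the pullback of $\rho_{m(x)}$ to $F$. Write $g_s=\sigma_{p_s}$, $g_0=\tau$, and $g_\infty=\iota$. The values $\rho_x(g_t)$ do not depend on $x$, and equal $-1$ for $t\in S$. On the other generators, $\rho_x$ is trivial.

Given $u\in\Z_2^{S_0}$, set $u_\infty=0$. Since $F$ is free, there is a unique continuous cocycle $\kappa_{x,u}:F\to\Z_2(\rho_x)$ that sends each $g_t$ to $u_t$ and sends the other generators to $0$.

\begin{defn}
\label{defn:M}
Define $M(x):\Z_2^{S_0}\to\Z_2^{S\setminus\{*\}}\oplus\Z_2^\Omega$ by
\[M(x)u=\Big(\big(\kappa_{x,u}(\widetilde\phi_{p_s})+\tfrac12(\rho_x(\widetilde\phi_{p_s})-1)u_s\big)_{s\ne*},\ \ \big(\kappa_{x,u}(\widetilde\sigma)\big)_{\sigma\in\Omega}\Big).\]
We view $M(x)$ as a matrix, using a fixed basis of $\Z_2^\Omega$ in which $L$ is cut out by the first coordinate. This first row and the rows indexed by $S\setminus\{*\}$ are the \emph{equation rows}. The others are the \emph{value rows}. There are $|S|$ equation rows and $|S|+1$ columns.
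\end{defn}

The reduction of $\kappa_{x,u}$ mod $2$ is the quadratic character of $a_u$. We also have
\begin{equation}
\label{eq:diag}
\rho_x(\widetilde\phi_{p_s})=p_s\cdot\left(\frac{m(x)/p_s}{p_s}\right).
\end{equation}
So the reduction $\overline M$ of $M(x)$ mod $2$ depends only on the pattern, and is given by
\[\overline Mu=\big(((Ru)_s)_{s\ne*},\ \cl(a_u)\big).\]
We attach to each pattern the group
\[\Sel=\{u\in\FF_2^{S_0}:\ Ru=0\text{ and }\cl(a_u)\in\overline L\}.\]

\begin{prop}
\label{prop:solution}
Suppose $m=m(x)$ lies in $\msM$. Then $\Sel$ is the kernel of the equation rows of $\overline M$. Furthermore, there is $u(x)\in\Z_2^{S_0}$ satisfying
\[M(x)u(x)=(0,\loc(\kappa_m))\]
whose reduction $\overline u$ mod $2$ is nonzero and satisfies $a_{\overline u}=A(m)$.
\end{prop}
\begin{proof}
If $\cl(a_u)$ lies in $\overline L$, then Hilbert reciprocity and Proposition \ref{prop:local} give $\sum_s(Ru)_s=(a_u,m)_2=0$. So the equation at $*$ follows from the others, giving the first claim.

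Take $u(x)_t=\kappa_m(g_t)$. The pullback of $\kappa_m$ to $F$ agrees with $\kappa_{x,u(x)}$ on the generators, so the two are equal. Since $p=p_s$ is odd and $\rho_m(\sigma_p)=-1$, applying $\kappa_m$ to \eqref{eq:tame} gives
\[\kappa_m(\phi_p)+\rho_m(\phi_p)\kappa_m(\sigma_p)=\kappa_m(\sigma_p)-\kappa_m(\phi_p).\]
This says that row $s$ kills $u(x)$. Finally, $\kappa_m$ reduces to the character of $A(m)$, and $A(m)\ne1$.
\end{proof}

\section{Fixed point Selmer groups of random patterns}
\label{sec:redei}

The \emph{core} of a pattern is the part that involves no large index. The \emph{own bits} of a large index $s$ are $\cl(p_s)\in\msC_0$ and the symbols $[p_t/p_s]$ with $t\in S\setminus\Slg$. The \emph{edge bits} consist of one symbol $[p_t/p_s]$ for each unordered pair of large indices. These data determine the pattern through the relation $[p_s/p_t]=[p_t/p_s]+\alpha_s\alpha_t$.

In this section, we fix any core and choose the own bits and edge bits independently and uniformly. The event $\cl(m)=\theta$ then has probability $1/|\msC_0|$.

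\subsection{Balanced patterns}
A row vector $w$ for $\overline M$ consists of coordinates $(w_s)_{s\in S}$ with $w_*=0$ and a linear form $\lambda$ on $\msC$. By quadratic reciprocity, for $s\in S$ we have
\begin{equation}
\label{eq:left}
(w\overline M)_s=\sum_{t\in S\setminus\{s\}}[p_t/p_s](w_s+w_t)+\alpha_s\sum_{t\in S}\alpha_tw_t+\nu\beta_sw_s+\lambda(\cl(p_s)).
\end{equation}

\begin{defn}
A function $z:S\to\FF_2$ is \emph{balanced} if $|\sum_{s\in I}(-1)^{z_s}|\le N^{2/3}$ when $I$ is the set of early indices, the set of late indices, or $\Slg$.

Call a row vector $w$ \emph{nearly null} if the support of $w\overline M$ is a set of at most $\log N$ large indices. A pattern is \emph{balanced} if $s\mapsto u_s+w_s$ is balanced whenever $u\in\Sel$, $w$ is nearly null, and $(u,w)\ne(0,0)$.
\end{defn}

\begin{prop}
\label{prop:balanced}
A random pattern is balanced with probability $1-O(\exp(-N^{1/4}))$.
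\end{prop}
\begin{proof}
Write $n=|\Slg|$. Fix $\lambda$, the vector $w\overline M$, and the coordinates of $u$ and $w$ outside $\Slg$. There are $\exp(O((\log N)^2))$ ways to do this. So it suffices to show that an offending pair with these data exists with probability $O(\exp(-N^{1/3}/4))$. We will use only the equations \eqref{eq:Redei} and \eqref{eq:left} at large $s$.

First suppose $u\ne0$ is constant on $\Slg$. For each large $s$, the expression \eqref{eq:Redei} is then a nonzero linear form in the own bits of $s$. So $Ru=0$ has probability at most $2^{-n}$. Next suppose $w\ne0$ is constant on $\Slg$, and hence zero there. Then
\[(w\overline M)_s=\sum_{t\notin\Slg}w_t[p_s/p_t]+\lambda(\cl(p_s)).\]
This is a nonzero form in the own bits of $s$ unless all $w_t$ vanish and $\lambda$ is the $2$-adic valuation. In that case $(w\overline M)_0=1$, so $w$ is not nearly null. We may therefore assume that each of $u$ and $w$ is either zero or nonconstant on $\Slg$.

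Now fix the own bits. Take $z:\Slg\to\FF_2^k$ to be $u$, $w$, or $(u,w)$, and suppose its values affinely span $\FF_2^k$. Changing the edge bit $\{s,t\}$ adds $z_s+z_t$ to the corresponding equations at $s$ and at $t$. A linear combination of the equations with coefficients $\xi:\Slg\to\FF_2^k$ is thus independent of the edge bits exactly when
\begin{equation}
\label{eq:xi}
(\xi_s+\xi_t)\cdot(z_s+z_t)=0
\end{equation}
for all large $s,t$. If $z_{t_0},\dots,z_{t_k}$ affinely span, then the vectors $z_s+z_{t_i}$ span $\FF_2^k$ for each $s$. So $\xi$ is determined by $\xi_{t_0},\dots,\xi_{t_k}$, and the equations hold with probability $O(2^{-kn})$.

By Hoeffding's inequality, the proportion of unbalanced functions on $\Slg$ is $O(\exp(-N^{1/3}/4))$. A union bound now handles the pairs where $u$ or $w$ is zero, and the pairs where none of $u$, $w$, and $u+w$ is constant on $\Slg$.

This leaves the case where $u$ is balanced and $u+w$ is constant on $\Slg$. There are at most $2^{n+1}$ such pairs. The edge bits cancel from the sum of \eqref{eq:Redei} and \eqref{eq:left}. After guessing the value of $\sum_t\alpha_tw_t$, this sum is a linear form in the own bits of $s$ in which $\alpha_s$ has coefficient $u_s$ plus a constant. It is nonzero for at least $n/3$ indices $s$, so the own bits satisfy the resulting conditions with probability $O(2^{-n/3})$. Given the own bits, $Ru=0$ has probability $O(2^{-n})$. So this case contributes $O(2^{-n/3})$.
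\end{proof}

To discard the unbalanced patterns from moments, we need a rough bound.

\begin{prop}
\label{prop:rough}
For fixed $k$, the mean of $|\Sel|^k$ is at most $\exp(O_k((\log N)^2))$. The contribution of the unbalanced patterns to this mean tends to $0$.
\end{prop}
\begin{proof}
Take $R'$ to be the square submatrix of $R$ indexed by $\Slg\setminus\{*\}$, and write $n'$ for its size. Given the own bits, $R'$ is a fixed matrix plus a uniformly random symmetric matrix, with the edges at $*$ randomizing the diagonal. It kills a given $r$-dimensional subspace with probability at most $2^{-rn'+r(r-1)/2}$. There are $O(2^{r(n'-r)})$ such subspaces, so $\dim\ker R'\ge r$ has probability $O(2^{-r(r+1)/2})$. The first claim follows since
\[\dim\Sel\le\dim\ker R'+(\log N)^2+2.\]
The second follows from the first, Proposition \ref{prop:balanced}, and the Cauchy--Schwarz inequality.
\end{proof}

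\subsection{Moment calculations}
We now condition on $\cl(m)=\theta$. Call a tuple $(u^1,\dots,u^k)$ of vectors in $\FF_2^{S_0}$ \emph{spread} if $z_s=(u^1_s,\dots,u^k_s)$ takes every value in $\FF_2^k$ as $s$ ranges over $\Slg$. We write $a_i$ for $a_{u^i}$.

\begin{prop}
\label{prop:moments}
The expected number of spread tuples in $\Sel^k$ is at most $2^k$. The expected number with $(\cl(a_i))_i$ equal to a given element of $\overline L^k$ does not depend on that element.
\end{prop}
\begin{proof}
Fix $(z_s)_{s\in S}$ taking every value on $\Slg$. For the moment, also fix the $u^i_0$ and all the classes $\cl(p_s)$. We consider the $k|S|$ equations $Ru^i=0$ as affine equations in the symbols that involve a large index. The linear combinations that do not depend on these symbols correspond to the $\xi:S\to\FF_2^k$ satisfying \eqref{eq:xi} for all $s\in S$ and $t\in\Slg$.

These $\xi$ are exactly the functions $\xi_s=\xi'+Yz_s$, where $\xi'$ is constant and $Y$ is an alternating matrix. Indeed, after subtracting a constant, we may assume that $\xi$ vanishes at a large index where $z$ does. Then \eqref{eq:xi} gives $\xi_s\cdot z_s=0$, and hence $\xi_s\cdot z_t=\xi_t\cdot z_s$. Taking $z_t$ to run through the standard basis gives the claim.

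The system thus has rank $k|S|-k-\binom k2$. From \eqref{eq:Redei} and quadratic reciprocity, we have
\begin{align*}
\sum_{s\in S}(Ru^i)_s&=(a_i,m)_2,\\
\sum_{s\in S}\big(u^j_s(Ru^i)_s+u^i_s(Ru^j)_s\big)&=(a_i,a_j)_2+\sum_{s\in S}\alpha_su^i_su^j_s.
\end{align*}
The system is consistent exactly when these expressions vanish for all $i$ and all $i<j$. The first vanishes whenever $\cl(a_i)\in\overline L$.

Now let the classes $\cl(p_s)$ vary. The functions $1$, $u^i$, and $u^iu^j$ for $i<j$ are linearly independent on $\Slg$. So, given $\cl(m)=\theta$, the classes in $\msC_0$ of the odd parts of the $a_i$ and the $\binom k2$ sums $\sum_s\alpha_su^i_su^j_s$ are independent and uniform. A prescribed value of $(\cl(a_i))_i$ in $\overline L^k$ determines the $u_0^i$. The probability that the tuple has these classes and lies in $\Sel^k$ is then
\[|\msC_0|^{-k}\cdot2^{-\binom k2}\cdot2^{-k|S|+k+\binom k2}=|\overline L|^{-k}\cdot2^{k-k|S|}.\]
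Summing over the at most $2^{k|S|}$ choices of $(z_s)_s$ gives the proposition.
\end{proof}

\subsection{From moments to a random Selmer element}
As in Proposition \ref{prop:solution}, the group $\Sel$ is cut out by $|S|$ equations in $|S|+1$ unknowns, so it is nonzero.

\begin{prop}
\label{prop:first}
Fix $J\ge1$, and choose a set $S'$ of $J$ large indices. Choose a random pattern with $\cl(m)=\theta$, and then choose $u$ uniformly from $\Sel\setminus\{0\}$. As $H$ tends to infinity, the distribution of $(\cl(a_u),(u_s)_{s\in S'})$ tends to the uniform distribution on $\overline L\times\FF_2^{S'}$. The convergence is uniform in the grid, the core, and $S'$.
\end{prop}
\begin{proof}
The distribution of the pair consisting of the pattern and $u$ is invariant under permutations of $\Slg$, and these permutations preserve $\cl(a_u)$. So, given $\cl(a_u)$ and the number of large $s$ with $u_s=1$, the set of such $s$ is uniformly distributed. By Proposition \ref{prop:balanced}, this number is $(\frac12+o(1))|\Slg|$ with probability $1-o(1)$. It therefore suffices to prove that $\cl(a_u)$ equidistributes.

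Take $\psi$ to be a nontrivial character of $\overline L$. Take $b_r$ to be the contribution to the mean of $\psi(\cl(a_u))$ from the balanced patterns with $\dim\Sel=r$. For fixed $k\ge 1$ and large $H$, a tuple in $\Sel^k$ for a balanced pattern is spread if and only if it is linearly independent. Writing $P_k(Z)=\prod_{i=0}^{k-1}(Z-2^i)$, Propositions \ref{prop:rough} and \ref{prop:moments} give
\[\sum_{r\ge1}b_rP_k(2^r)=o(1)\quad\text{and}\quad\sum_{r\ge1}|b_r|P_k(2^r)\le2^k.\]

Given any sequence of grids and cores with $H$ tending to infinity, pass to a subsequence where each $b_r$ has a limit $b'_r$. The second bound for $k+1$ lets us pass to the limit in the first sum, so $\sum_rb'_rP_k(2^r)=0$ for all $k\ge1$. Taking $k=r$ in the second bound gives $b'_r\ll2^{r-r^2}$.

The function $G(z)=\sum_{r\ge1}b'_rz^r$ is then entire, and is $O(2^{(t+1)^2/4})$ on the circle $|z|=2^t$. The $P_k$ span the polynomials vanishing at $1$, so $G(2^i)=G(1)$ for all $i\ge0$. By Jensen's formula, a nonzero entire function vanishing at every $2^i$ has maximum at least $2^{t^2/2-O(t)}$ on this circle. So $G$ is constant, and every $b'_r$ is zero. The second bound for $k=1$ now shows that $\sum_rb_r$ tends to $0$, as needed.
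\end{proof}

\section{Ignorable characters}
\label{sec:ignorable}

We now return to the grid itself and study the higher digits of $M(x)$. Given matrices $c$ and $M$ of the same shape, we write $\langle c,M\rangle=\sum_{s,t}c_{st}M_{st}$.

\begin{defn}
\label{defn:ignorable}
Take $j\ge1$, and take $c$ to be an integer matrix of the same shape as $M(x)$. We set $c_{*t}=0$ for all $t$. We call $c$ \emph{ignorable at depth $j$} if there are distinct early indices $t_0,\dots,t_j$ and a late index $b$ so that, among the entries $c_{st}$ with distinct $s,t\in\{t_0,\dots,t_j,b\}$, the entry $c_{bt_0}$ is odd and all others are even.
\end{defn}

\begin{prop}
\label{prop:ignorable}
Suppose $c$ is ignorable at depth $j$. Choose a pattern, and take $1_\pi$ to be the indicator of the points of $X$ with this pattern. Then
\[\EE\left|\avg_{x\in X}\ 1_\pi(x)\exp\left(2\pi i\,\frac{\langle c,M(x)\rangle}{2^{j+1}}\right)\right|\ll_j\exp(-N^9),\]
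where the expectation is over the choices in Notation \ref{notat:random}.
\end{prop}

The rest of this section proves this proposition.

\subsection{Isolating the top term}
The Magnus embedding sends each generator $h$ of $F$ to $1+Y_h$ in the ring of noncommutative power series over $\Z_2$; see \cite{Mor}. For $y\in F$, write $\mu(h_1,\dots,h_r;y)$ for the coefficient of $Y_{h_1}\cdots Y_{h_r}$ in the image of $y$. Substituting
\[Y_h\mapsto\begin{pmatrix}\rho_x(h)-1&\kappa_{x,u}(h)\\0&0\end{pmatrix}\]
and reading off the upper right entry gives
\begin{equation}
\label{eq:Magnus}
\kappa_{x,u}(y)=\sum_{r\ge1}\ \sum_{s_1,\dots,s_r\in S_0\cup\{\infty\}}\mu(g_{s_1},\dots,g_{s_r};y)\cdot u_{s_r}\prod_{i<r}(\rho_x(g_{s_i})-1).
\end{equation}
Each factor $\rho_x(g_{s_i})-1$ is even and independent of $x$. So only the words of length $r\le j+1$ matter mod $2^{j+1}$.

Take $I=\{t_0,\dots,t_j,b\}$, and expand $\langle c,M(x)\rangle$ using Definition \ref{defn:M} and \eqref{eq:Magnus}. A term from row $s$ depends only on $p_s$ and on the coordinates of $x$ indexed by its word. A term from a row of $\Z_2^\Omega$ depends only on the latter. So a term can involve all $j+2$ coordinates in $I$ only if it comes from a row $s\in I$ and its word is an ordering of $I\setminus\{s\}$. Its coefficient is then $(-2)^jc_{ss_r}$, which vanishes mod $2^{j+1}$ unless $s=b$ and $s_r=t_0$. The sum of these terms is $2^j\Psi(x)$, where
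\[\Psi(x)=\sum_{(s_1,\dots,s_j)}\mu(g_{s_1},\dots,g_{s_j},g_{t_0};\widetilde\phi_{p_b})\bmod 2\]
and the sum is over the orderings of $\{t_1,\dots,t_j\}$.

On the points with the chosen pattern, \eqref{eq:diag} is a function of $p_s$ alone. The indicator $1_\pi$ is a product of functions of at most two coordinates, and $|I|\ge3$. The summand in Proposition \ref{prop:ignorable} therefore has the form
\[(-1)^{\Psi(x)}\prod_{s\in I}f_s(x),\]
where $|f_s|\le1$ and $f_s$ does not depend on $p_s$.

Fix the coordinates outside $I$, and apply the Cauchy--Schwarz inequality once for each $s\in I$ to remove $f_s$. This is the usual box norm inequality; see \cite[Appendix B]{GT}. It bounds the $2^{j+2}$th power of the magnitude of our average by
\begin{equation}
\label{eq:box}
\avg_{(q_i^0,q_i^1)_i}\Big(\avg_{q\in X_b}(-1)^{\Phi(\widetilde\phi_q)}\Big)^2.
\end{equation}
Here $q_i^0$ and $q_i^1$ range over $X_{t_i}$ for $0\le i\le j$. Writing $h_i^e=\sigma_{q_i^e}$, the function $\Phi:F\to\FF_2$ is
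\[\Phi(y)=\sum_{e\in\{0,1\}^{j+1}}\ \sum_{(i_1,\dots,i_j)}\mu\big(h_{i_1}^{e_{i_1}},\dots,h_{i_j}^{e_{i_j}},h_0^{e_0};y\big),\]
with the inner sum over the orderings of $\{1,\dots,j\}$. The expression \eqref{eq:box} does not depend on the coordinates outside $I$. By H\"older's inequality, it suffices to show that its expectation is $O_j(\exp(-N^{10}/2))$.

\subsection{Applying the Chebotarev density theorem}
If there is an $\exp(e^{N/3})$-exceptional conductor, it has an odd prime factor once $H$ is large, and we fix one. Discard the tuples $(q_i^0,q_i^1)_i$ that contain this prime or have a repeated entry. By \eqref{eq:Xs}, they form a proportion $O_j(\exp(-N^{10}/2))$ of all tuples. Fix one of the remaining tuples, and take $\Sigma'$ to be its set of $2j+2$ primes.

Take $\overline F$ to be the image of $F$ under the Magnus map after reducing mod $2$, discarding the terms of degree above $j+1$, and setting $Y_h=0$ for every generator other than the $h_i^e$. This group has order $O_j(1)$, and $\Phi$ factors through it.

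We claim that $(-1)^\Phi$ has mean zero on $\overline F$. Consider the commutator
\[\gamma=[h_1^0,[h_2^0,\dots,[h_j^0,h_0^0]\dots]].\]
Its image in $\overline F$ is $1$ plus the corresponding iterated Lie bracket of the variables. Exactly one monomial of this bracket ends with the variable of $h_0^0$. So $\Phi(y\gamma)=\Phi(y)+1$ for all $y$, giving the claim.

Take $\overline\Gamma$ to be the quotient of $\overline F$ by the image of $\ker(F\to\Gamma)$. This is the Galois group of a field $E$ of degree $O_j(1)$ that is unramified outside $\Sigma'\cup\{2,\infty\}$. The closed normal subgroup of $\Gamma$ generated by $\iota$, $\tau$, and the $\sigma_p$ with $p\notin\Sigma'$ is unchanged when these $\sigma_p$ are conjugated. So $E$ and the map $\overline F\to\overline\Gamma$ depend on our random choices only through the $\sigma_p$ with $p\in\Sigma'$. We now condition on these elements.

The images of the $\widetilde\phi_q$ in $\overline F$ for $q\in X_b$ are then independent. Each is uniformly distributed on the preimage of the Frobenius class of $q$ in $\overline\Gamma$. The expectation of $(-1)^{\Phi(\widetilde\phi_q)}$ is thus $\omega(\textup{Frob}\,q)$, where $\omega$ is a class function on $\overline\Gamma$ of magnitude at most $1$. By the claim, $\omega$ has mean zero. Independence gives
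\begin{equation}
\label{eq:variance}
\EE\Big(\avg_{q\in X_b}(-1)^{\Phi(\widetilde\phi_q)}\Big)^2\le\Big(\avg_{q\in X_b}\omega(\textup{Frob}\,q)\Big)^2+\frac1{|X_b|}.
\end{equation}

Write $n_E$ and $\Delta_E$ for the degree and absolute discriminant of $E$. Since the $t_i$ are early, $\log\Delta_E\ll_je^{N/4}$. For $\log T\ge10n_E(\log\Delta_E)^2$, the theorem of Lagarias and Odlyzko \cite{LO} gives
\[\sum_{q\le T}\omega(\textup{Frob}\,q)\ll_jT^{\beta}+T\exp\big(-c_j\sqrt{\log T}\big)\]
for some $c_j>0$, where the sum is over unramified primes. The first term occurs only if $\zeta_E$ has a real zero $\beta\ge1-1/(4\log\Delta_E)$, and such a zero is simple. By Stark \cite[Theorem 3]{Sta}, a simple real zero of $\zeta_E$ is a zero of the zeta function of a subfield of degree at most $2$. The quadratic subfields of $E$ have conductor below $\exp(e^{N/3})$, and none has the exceptional conductor. So $1-\beta\gg e^{-N/3}$.

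Since $b$ is late, the endpoints $T$ of its interval satisfy $\log T\ge e^{3N/4}$, and the theorem applies. With \eqref{eq:Xs}, we find that the average on the right of \eqref{eq:variance} is $O_j(\exp(-e^{N/4}))$. So \eqref{eq:variance} is $O_j(\exp(-N^{10}/2))$, which proves Proposition \ref{prop:ignorable}.\qed

\section{Gridding}
\label{sec:gridding}

Distinct grids give disjoint sets of integers, once we identify grids that differ by a relabeling of $S$.

\begin{prop}
\label{prop:gridding}
All but $o(H)$ elements of $\msM(H)$ have the form $m(x)$ for a point $x$ of a good grid.
\end{prop}
\begin{proof}
The sum of $1/p$ over any one of our intervals is $O(N^{-2})$, and its sum over $p\le H$ is $O(N)$. So $O(H/N)$ integers up to $H$ have two prime factors in the same interval. Every other element of $\msM(H)$ comes from a grid.

The sums of $1/p$ over all primes up to $H$, over the early range, and over the late range up to $H$ are asymptotic to $N$, $N/4$, and $N/4$. The sum over the primes below the large range is $O(\log N)$. By the Tur\'an--Kubilius and Markov inequalities, condition (2) of Definition \ref{defn:grid} fails for $o(H)$ integers.

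Given (2), the integers from one grid agree up to a factor $1+O(1/N)$. So condition (1) removes $O(H/N)$ further integers. If condition (3) fails for the exceptional conductor $q$, then $m$ is divisible by a fixed integer of size $\gg q$. Since $q$ tends to infinity, this removes $o(H)$ integers.
\end{proof}

\begin{prop}
\label{prop:model}
Choose $x$ uniformly from a good grid. The distribution of its pattern is within $o(1)$ in total variation of the distribution obtained by keeping its core and choosing the own bits and edge bits uniformly.
\end{prop}
\begin{proof}
There are $\exp(O(N^2))$ patterns. So it suffices to fix a core and a nontrivial character of the own bits and edge bits, and to show that this character times the indicator of the core has mean $O(\exp(-N^3/4))$ on $X$. As in \cite[Section 6]{Smi2}, there are two cases.

Suppose the character involves a symbol $[p_t/p_s]$ where $s$ is large and $p_t$ is not small. After fixing the other coordinates, we are left with a bilinear sum in this symbol. For coefficients of magnitude at most $1$ supported on odd squarefree integers, \cite[Lemma 15]{FK07} gives
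\[\sum_{k\le T}\sum_{k'\le T'}y_k\,y'_{k'}\left(\frac k{k'}\right)\ll TT'\min(T,T')^{-1/3}.\]
By \eqref{eq:Xs}, our mean is $O(e^{4N}\exp(-N^3/3))$.

Otherwise, there is a large $s$ so that, with the other coordinates fixed, the summand is a constant times a nonprincipal real Dirichlet character $\chi(p_s)$. By conditions (2) and (3) of Definition \ref{defn:grid}, the conductor of $\chi$ is below $\exp(N^5)$ and is not exceptional. For $T\ge\exp(N^{10})$, we then have
\[\sum_{p\le T}\chi(p)\ll T^{1-c/N^5}+T\exp(-c\sqrt{\log T})\ll T\exp(-cN^5)\]
for an absolute $c>0$ \cite[Chapter 20]{Dav}. By \eqref{eq:Xs}, this suffices.
\end{proof}

\section{Finding the distribution of the fundamental unit}
\label{sec:distribution}

We know that $A(m)$ corresponds to a nonzero element of $\Sel$. It remains to show that this element is chosen uniformly, and that the higher digits of $\loc(\kappa_m)$ are uniform as well.

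\subsection{Reducing to a matrix of bounded size}
Fix $r_0\ge1$. Consider a balanced pattern with $\cl(m)=\theta$ and with $r=\dim\Sel\le r_0$. No nonzero element of $\Sel$ vanishes on $\Slg$, so we may choose a set $D$ of $r$ large indices for which $\Sel\to\FF_2^D$ is bijective. The columns outside $D$ of the equation rows of $\overline M$ are then linearly independent. Choose equation rows that meet these columns in an invertible block. For $x$ with this pattern, write
\[M(x)=\begin{pmatrix}M_{11}&M_{12}\\M_{21}&M_{22}\end{pmatrix},\]
with $M_{11}$ this block, and consider the Schur complement
\[K(x)=M_{22}-M_{21}M_{11}^{-1}M_{12}=\begin{pmatrix}K'(x)\\K''(x)\end{pmatrix}.\]
Here $K'$ comes from the $r-1$ remaining equation rows, and $K''$ comes from the value rows. Both have $r$ columns. The pattern determines $K$ mod $2$, and $K'$ is zero mod $2$. We regard $K''$ as a map from $\Z_2^D$ to $L$.

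By Proposition \ref{prop:solution}, the restriction $z(x)$ of $u(x)$ to $D$ is primitive and satisfies
\begin{equation}
\label{eq:z}
K'(x)z(x)=0,\qquad K''(x)z(x)=\loc(\kappa_{m(x)}).
\end{equation}

\begin{prop}
\label{prop:Schur}
Fix $k\ge2$. Choose $x$ uniformly from $X$, independently of the choices in Notation \ref{notat:random}. Given a pattern as above, consider the probability that $x$ has this pattern and that $K(x)$ equals a given lift mod $2^k$ of its reduction mod $2$. Up to an error $O_{k,r_0}(\exp(-N^8))$, this probability does not depend on the lift.
\end{prop}
\begin{proof}
By Fourier inversion, it suffices to bound the mean of
\[1_\pi(x)\exp\big(2\pi i\,\langle\gamma,K(x)\rangle/2^{j+1}\big),\]
where $1\le j<k$ and $\gamma$ is an integer matrix that is nonzero mod $2$. View the exponential as a function $f$ of $M$ mod $2^{j+1}$, extended by zero to the matrices that do not reduce to $\overline M$. Take
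\[V=\begin{pmatrix}-M_{21}M_{11}^{-1}&1\end{pmatrix}\bmod 2,\qquad W=\begin{pmatrix}-M_{11}^{-1}M_{12}\\1\end{pmatrix}\bmod 2.\]
The columns of $W$ are a basis of $\Sel$. The rows of $V$ are independent, and $V\overline M$ is supported on the columns in $D$. So every vector in the row space of $V$ is nearly null once $H$ is large.

Adding $2^jM'$ to $M$ adds $2^jVM'W$ to $K$ mod $2^{j+1}$. It follows that the Fourier expansion of $f$ involves only the characters $\exp(2\pi i\langle c,M\rangle/2^{j+1})$ with
\[c\equiv V^{\top}\gamma W^{\top}\bmod 2.\]
Taking $e\ge1$ to be the rank of $\gamma$ mod $2$, we may write $c_{st}\equiv\sum_{i\le e}w^i_su^i_t$ mod $2$. Here the $u^i$ are independent elements of $\Sel$, and the $w^i$ are independent elements of the row space of $V$.

Since the pattern is balanced, every nontrivial linear combination of the $2e$ functions $u^i,w^i$ on $S$ is balanced. So the tuple $((u^i_s)_i,(w^i_s)_i)$ takes each value in $\FF_2^{2e}$ at least $4^{-e}N/5-N^{2/3}$ times on the early indices, and likewise on the late indices. We may thus choose
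\begin{itemize}
\item early indices $t_1,\dots,t_j$ where all $2e$ functions vanish;
\item an early index $t_0$ where only $u^1$ is nonzero; and
\item a late index $b$ where only $w^1$ is nonzero.
\end{itemize}
These indices show that $c$ is ignorable at depth $j$. The expansion of $f$ has $\exp(O_k(N^2))$ terms with coefficients of magnitude at most $1$, so the result follows from Proposition \ref{prop:ignorable}.
\end{proof}

\subsection{The distribution on a grid}
\begin{prop}
\label{prop:grid}
Fix $J\ge1$. Given a good grid, take $S'$ to index its $J$ largest primes, and choose $S''\subseteq S'$. Choose $x$ uniformly among the points with $m=m(x)\in\msM$. The probability that
\[\ve_m\in U'_v\text{ for all }v\in\msV\quad\text{and}\quad\{s\in S':\ p_s\mid A(m)\}=S''\]
is $2^{-J}\varrho+o(1)$, uniformly in the grid.
\end{prop}
\begin{proof}
This event does not depend on the choices in Notation \ref{notat:random}, so we may average over them. By Propositions \ref{prop:balanced} and \ref{prop:model}, together with the case $k=1$ of Proposition \ref{prop:moments}, the pattern is balanced with $\dim\Sel\le r_0$ outside an event of probability $O(2^{-r_0})+o(1)$.

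Fix such a pattern, and first suppose $K$ is Haar distributed among the $2$-adic lifts of its reduction. Then $K'/2$ is a Haar random $(r-1)\times r$ matrix. Almost surely, its kernel is spanned by a primitive vector $z$, unique up to $\Z_2^\times$. The distribution of this kernel is invariant under $\textup{GL}_r(\Z_2)$. So the element $u\in\Sel$ restricting to $z$ mod $2$ is uniform on $\Sel\setminus\{0\}$. The matrix $K''$ is independent of $K'$. So, given $z$, the vector $K''z$ is Haar distributed on the coset of $2L$ in $L$ given by $\cl(a_u)$.

On the open set of full measure where $K'$ has rank $r-1$, both $u$ and the condition $K''z\in\Lambda$ are locally constant in $K$. So they are determined by $K$ mod $2^k$ outside a set whose measure tends to $0$ with $k$. This is uniform in the pattern, as there are finitely many possibilities for $K$ mod $2$ with $r\le r_0$.

There are $\exp(O(N^2))$ patterns, so the errors in Proposition \ref{prop:Schur} have sum $o(1)$. We may therefore replace $K(x)$ by the Haar distributed matrix at a total cost of $o(1)$. By \eqref{eq:z} and Propositions \ref{prop:local} and \ref{prop:solution}, our event then becomes
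\[K''z\in\Lambda\quad\text{and}\quad\{s\in S':\ u_s=1\}=S''.\]

By Propositions \ref{prop:first} and \ref{prop:model}, the pair $(\cl(a_u),(u_s)_{s\in S'})$ is uniform on $\overline L\times\FF_2^{S'}$ up to an error $O(2^{-r_0})+o(1)$. Up to the same error, $(K''z,(u_s)_{s\in S'})$ is Haar distributed on $L\times\FF_2^{S'}$. Since $\Lambda$ has index $\varrho^{-1}$, letting $r_0$ tend to infinity gives the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given squarefree $m\le H$, take $m_J$ to be what remains after removing its $J$ largest prime factors. Every prime factor of $m_J$ is at most $H^{1/J}$, so
\[\sum_{m\le H}\log m_J\le H\sum_{p\le H^{1/J}}\frac{\log p}p\ll\frac{H\log H}J.\]
Both $A(m)$ and any divisor of $m$ agree with their parts supported on the $J$ largest prime factors up to a factor of at most $2m_J$. Replace them by these parts on the two sides of Theorem \ref{thm:main}. Since $\varphi$ is uniformly continuous on $[0,2]$, this changes each side by at most $\epsilon_JH+o(H)$, where $\epsilon_J$ tends to $0$ as $J$ grows.

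By Proposition \ref{prop:gridding}, we may compare the two modified sums on one good grid at a time. On such a grid, the ratios $\log p_s/\log m(x)$ are constant up to $o(1)$. A uniformly chosen divisor of $m$ contains each subset of the $J$ largest primes with probability $2^{-J}$. So Proposition \ref{prop:grid} shows that the modified sums agree up to $o(H)$. Letting $J$ tend to infinity gives the theorem.
\end{proof}

\end{document}
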